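\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Rot}{Rot}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{{\cal H}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cU}{{\cal U}}
\newcommand{\cW}{{\cal W}}
\newcommand{\eps}{\varepsilon}

\title{Non-integrable analytic diffeomorphisms of $S^2$\\ with entropy zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct real analytic area preserving diffeomorphisms of $S^2$ that have zero topological entropy and infinitely many periodic points, but no non-constant analytic first integral. They can be taken arbitrarily close to an integrable twist on an arbitrarily large complex domain. Any compact nowhere dense set of heights can be prescribed as the locus where local integrability fails. In particular, all $C^1$ first integrals can be forced to be critical on a set of nearly full area. As an application we obtain, for every irrational rotation number, an analytic elliptic fixed point with non-zero twist and divergent Birkhoff normal form in a system without horseshoes.
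\end{abstract}

\section{Introduction and Statement of Results}

Franks and Handel \cite{fh} showed that a smooth area preserving diffeomorphism of $S^2$ with entropy zero, infinite order and at least three periodic points resembles an integrable system. Away from the fixed points its recurrence takes place in invariant annuli, and on each annulus the rotation number is a continuous invariant function. Le Calvez and Tal \cite{lct} extended the theory to homeomorphisms. Bump functions make it easy to build smooth examples of this kind with a very complicated set of island chains. It is natural to ask whether, for real analytic maps, the resemblance becomes integrability.

There are reasons to expect that it might. The converse holds: positive entropy produces a transverse homoclinic point \cite{katok}, and this excludes analytic first integrals \cite{moser}. (The corresponding statement for analytic geodesic flows has recently been proved in all dimensions \cite{cj,llz}.) Near an elliptic point, non-integrability is generic \cite{siegel}, but so are transverse homoclinic points \cite{zehnder}. To keep the entropy zero one must prevent the splitting of the separatrices of every island chain, with no local perturbations available. For automorphisms of $\C^2$, even one saddle connection is impossible \cite{ushiki}.

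The closest known counterexamples are Berger's transitive analytic pseudo-rotations \cite{berger1,berger2}. They have only two periodic points, which is the case set aside in \cite{fh}, and they have no twist. In this paper we show that the answer is also negative under the hypotheses of \cite{fh}, even for arbitrarily small perturbations of an integrable twist.

To say what small means, let
\[
Q=\{z=(x_1,x_2,y)\in\C^3 : x_1^2+x_2^2+y^2=1\},\qquad Q_r=\{z\in Q:|z|<r\}.
\]
The real locus of $Q$ is $S^2$, and the sets $Q_r$, $r>1$, are neighborhoods of $S^2$ that exhaust $Q$. For $t\in\C$ let $\Rot_t$ be the rotation of $Q$ through the angle $2\pi t$ about the $y$-axis. Denote normalized area on $S^2$ by $\mu$.

\begin{defn}
An {\em integrable twist} is a map $T(z)=\Rot_{\omega(y)}(z)$, where $\omega$ is an entire function that is real on $\R$ and satisfies $\omega'>0$ on $[-1,1]$. A {\em first integral} of $f$ on an invariant open set is a real function $\Phi$ with $\Phi\circ f=\Phi$.
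\end{defn}

Suppose that, to infinite order along an invariant circle, there are smooth area coordinates $(\theta,t)$ in which the circle is $t=0$ and $f$ is $(\theta,t)\mapsto(\theta+\hat\omega(t),t)$. We then call the formal series $\hat\omega$ a {\em normal form} along the circle. The same definition applies at an elliptic fixed point, using symplectic polar coordinates. If $\hat\omega(0)$ is irrational then this is the Birkhoff normal form, which is unique up to orientation conventions.

\begin{thm}\label{main}
Suppose that $T$ is an integrable twist, that $r>1$ and $\eta>0$, and that $\Lambda\subset[-1,1]$ is non-empty, compact and nowhere dense. Then there are a real analytic area preserving diffeomorphism $f$ of $S^2$ and a $C^\infty$ diffeomorphism $\Psi$ of $S^2$ with the following properties. Here $C_y$ is the $\Psi$-image of the parallel (or pole) at height $y$, and $Z=\bigcup_{y\in\Lambda}C_y$.
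\begin{enumerate}
\item $f$ extends holomorphically to $Q_r$, where $|f-T|<\eta$.
\item $f$ has zero topological entropy.
\item $\mu(Z)$ is half the Lebesgue measure of $\Lambda$. For $y\in\Lambda\cap(-1,1)$, the curve $C_y$ is an invariant analytic circle on which $f$ is analytically conjugate to a rotation, and the rotation number is strictly increasing in $y$. The points $C_{\pm1}$ are fixed, with the same rotation numbers as the poles have for $T$.
\item Every point of $Z$ is a limit of hyperbolic periodic points. Consequently the differential of every $C^1$ first integral on $S^2$ vanishes on $Z$.
\item If $y\in\Lambda$, every analytic first integral on a connected invariant open neighborhood of $C_y$ is constant. Every point outside $Z$ has a connected invariant open neighborhood that carries a non-constant analytic first integral.
\item For every $y\in\Lambda$, $f$ has a divergent normal form along $C_y$.
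\end{enumerate}
\end{thm}

Taking $\Lambda$ to be a Cantor set of large measure gives our first corollary.

\begin{cor}
For every $r>1$ and $\eta>0$, each integrable twist is $\eta$-close on $Q_r$ to an analytic area preserving diffeomorphism with entropy zero, all of whose $C^1$ first integrals are critical on a fixed set of measure greater than $1-\eta$.
\end{cor}

Thus these maps are not integrable even in the weak sense that asks for a $C^1$ integral which is regular almost everywhere. Taking $\omega(y)=\alpha+y-1$ and $\Lambda=\{1\}$ gives the second corollary. The twist condition in it is part of Proposition~\ref{limit}(3).

\begin{cor}
For every irrational $\alpha$ there is an analytic area preserving diffeomorphism of $S^2$ with entropy zero that has an elliptic fixed point with rotation number $\alpha$, non-zero first Birkhoff invariant and divergent Birkhoff normal form.
\end{cor}

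Krikorian \cite{krikorian} proved that divergence of the normal form is generic. The corollary shows that it can occur with no horseshoes at all. For flows, Gorni and Zampieri \cite{gz} gave an analytic Hamiltonian that is smoothly but not analytically integrable.

\begin{remark}
The theorem does not settle the strongest form of the question. By item (5), the examples are locally integrable on an open dense set. We do not know whether an analytic area preserving diffeomorphism with entropy zero can have a dense set of hyperbolic periodic points.
\end{remark}

Here is the plan of the proof. We remove from $Q$ a thin tube around a complex curve $y=\mathrm{const}$ on which the twist is periodic, and we glue in a complexified pendulum. The gluing respects the dynamics only if the frequency function outside the tube is exactly that of the pendulum. This forces a change of the frequency function everywhere, including at the tubes that were treated earlier. Sections~\ref{one} and~\ref{many} solve this matching problem. After infinitely many steps we have a smooth map that is holomorphic for a slightly deformed complex structure, and the deformation is removed by the lemma of Section~\ref{straight}.

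The idea of obtaining analyticity from an invariant complex structure is taken from Berger \cite{berger1,berger2}. The use of rapidly converging approximations goes back to Anosov and Katok \cite{ak}. In those constructions the approximating maps are conjugate to rotations, whereas each step here creates a new hyperbolic orbit with unsplit separatrices.

\section{Straightening}\label{straight}

Over any disk in $\C\setminus\{\pm1\}$ we have coordinates $(\theta,y)$ on $Q$, with $\theta\in\C/\Z$, given by
\[
(x_1,x_2)=\sqrt{1-y^2}\,(\cos2\pi\theta,\sin2\pi\theta).
\]
The form $\Omega_0=d\theta\wedge dy$ extends to a holomorphic symplectic form on $Q$ whose restriction to $S^2$ is $2\mu$. Our sign convention is that the Hamiltonian $K(y)$ has time one map $\Rot_{K'(y)}$. Let $J_0$ be the complex structure of $Q$ and let $\sigma$ be complex conjugation.

\begin{defn}
A {\em real structure pair} on $\overline Q_L$ consists of a smooth integrable almost complex structure $J$ and a closed non-vanishing form $\Omega$ of type $(2,0)$ for $J$, such that
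\[
\sigma_*J=-J,\qquad \sigma^*\Omega=\overline\Omega,\qquad \int_{S^2}\Omega=\int_{S^2}\Omega_0 .
\]
\end{defn}

The following lemma is a standard stability statement; compare \cite{berger2}.

\begin{lemma}\label{straighten}
Let $L>2$. If a real structure pair $(J,\Omega)$ on $\overline Q_L$ is sufficiently $C^\infty$-close to $(J_0,\Omega_0)$, then there is a holomorphic embedding $\Psi:(Q_{L-1},J)\to(Q,J_0)$ that commutes with $\sigma$ and satisfies $\Psi^*\Omega_0=\Omega$. It can be chosen to tend to the inclusion in $C^1$ as $(J,\Omega)$ tends to $(J_0,\Omega_0)$.
\end{lemma}

\begin{proof}
By the Newlander--Nirenberg theorem, $(Q_L,J)$ is a complex manifold. The function $|z|^2$ remains uniformly strictly plurisubharmonic for $J$, so $(Q_L,J)$ is Stein. We use the following form of H\"ormander's estimate \cite{demailly}. On a Stein surface with a strictly plurisubharmonic weight $\varphi$, every $\bar\partial$-closed $L^2$ form of type $(2,1)$ has a $\bar\partial$-primitive of no greater norm. Here norms are taken with weight $e^{-\varphi}$ in the metric $i\partial\bar\partial\varphi$.

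Apply this with $\varphi=|z|^2$ to $\bar\partial_Jz_k\wedge\Omega$, where $z_1,z_2,z_3$ are the coordinate functions. We obtain functions $u_k$, small in $L^2$, with $\bar\partial_Ju_k=\bar\partial_Jz_k$. By interior elliptic estimates they are $C^1$-small on $\overline Q_{L-1/4}$. The map $v=z-u$ to $\C^3$ is $J$-holomorphic. Replacing it by $(v+\overline{v\circ\sigma})/2$ makes it commute with conjugation. Then
\[
\Psi_1=v\big/\sqrt{v_1^2+v_2^2+v_3^2}
\]
is a holomorphic embedding of $(Q_{L-1/4},J)$ in $Q$, close to the inclusion, that commutes with $\sigma$. Its image contains $Q_{L-1/2}$.

The form $\Omega_1=(\Psi_1)_*\Omega$ is holomorphic and uniformly close to $\Omega_0$ on $Q_{L-1/2}$, and it has the same integral over $S^2$. Since $Q_{L-1/2}$ is Stein and retracts to $S^2$, we can write $\Omega_1-\Omega_0=d\beta$ with $\beta$ holomorphic. By the open mapping theorem $\beta$ can be taken small on any given compact set, and by averaging we may assume $\sigma^*\beta=\bar\beta$. Moser's argument applied to $\Omega_0+t\,d\beta$ now gives a holomorphic embedding $\Psi_2$ of $Q_{L-3/4}$, close to the inclusion and commuting with $\sigma$, with $\Psi_2^*\Omega_0=\Omega_1$. Take $\Psi=\Psi_2\Psi_1$.
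\end{proof}

For the rest of the paper we make the following
\vspace{.1in}

\noindent{\bf Standing Hypothesis:} {\em $T$, $r$, $\eta$ and $\Lambda$ are as in Theorem~\ref{main}, $K_0$ is a real primitive of $\omega$, and $L>r+3$ is so large that $T(\overline Q_{r+1})\subset Q_{L-2}$.}

\begin{defn}
A {\em model} is a real structure pair $(J,\Omega)$ on $\overline Q_L$ together with a smooth map $F:\overline Q_{r+1}\to Q_L$ that is $J$-holomorphic, preserves $\Omega$ and commutes with $\sigma$. Models are given the $C^\infty$ topology.
\end{defn}

\section{Opening one resonance}\label{one}

A holomorphic function is called {\em real} if it commutes with conjugation.

\begin{notn}\label{tube}
In this section $y_0\in(-1,1)$, $p/q$ is a fraction in lowest terms, and $h_0$ is a real holomorphic function near $y_0$ with $h_0'(y_0)=0$ and $h_0''(y_0)>0$. Let $\chi_0$ be the real local coordinate with $\chi_0(0)=y_0$, $\chi_0'(0)>0$ and
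\[
h_0(\chi_0(s))=c_0+s^2 .
\]
For a small $\delta>0$ put $\Delta(t)=\chi_0(\{|s|<t\delta\})$. We take $\delta$ so small that:
\begin{itemize}
\item $\chi_0$ is univalent on a neighborhood of $|s|\le12\delta$;
\item $\overline{\Delta(12)}$ lies in the domain of $h_0$ and does not contain $\pm1$;
\item there is a closed round disk $B$ with $\Delta(2)\subset B\subset\Delta(3)$.
\end{itemize}
Let $\cH$ be the Banach space of bounded holomorphic functions on $\Delta(12)$. Let $\cN$ be the Banach space of bounded holomorphic functions on $\C\setminus\overline{\Delta(2)}$ that vanish at infinity. Let $\cW$ be the Banach algebra of Laurent series $\sum a_ns^n$ with $\sum|a_n|(10\delta)^n<\infty$, let $\cW_+$ be its subalgebra of power series, and let $\Pi_+:\cW\to\cW_+$ be the projection.
\end{notn}

The rotational curves of the pendulum $w^2+\eps\cos2\pi q\theta$ at energy $s^2$ have action
\[
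A_\eps(s)=s\int_0^1\bigl(1-\eps s^{-2}\cos2\pi q\theta\bigr)^{1/2}d\theta,\qquad |s|^2>|\eps| .
\]
Write $\chi\in\cW_+$ as $\chi(s)=a(s^2)+s\,b(s^2)$, and define
\begin{equation}\label{I}
I(s)=a(s^2)+A_\eps(s)\,b(s^2).
\end{equation}
We will see that this is the action of the same pendulum for a modified symplectic form. For $\eps=0$ we have $I=\chi$.

The next lemma says that the regular part of the energy, as a function of the action, can be prescribed.

\begin{lemma}\label{match}
On a neighborhood $\cU$ of $(h_0,0)$ in $\cH\times\C$ there is a holomorphic map
\[
(h,\eps)\mapsto(\chi,c,N)\in\cW_+\times\C\times\cN,
\]
taking $(h_0,0)$ to $(\chi_0,c_0,0)$ and real data to real data, such that
\begin{equation}\label{energy}
(h+N)(I(s))=c+s^2\qquad\text{for }3\delta\le|s|\le10\delta .
\end{equation}
Moreover $N(h,0)=0$ for every $h$.
\end{lemma}

\begin{proof}
Consider $(h,\eps,\chi,c)$ near $(h_0,0,\chi_0,c_0)$. Then $I$ is uniformly close to $\chi_0$ on $\delta/4\le|s|\le10\delta$. We may therefore assume that $I$ is univalent on $\delta/2\le|s|\le9\delta$, and that for $1/2\le t\le10$ it maps the circle $|s|=t\delta$ into $\Delta(t+\frac14)\setminus\Delta(t-\frac14)$. Define
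\[
g(s)=c+s^2-h(I(s)),\qquad
N(y)=\frac1{2\pi i}\oint_{|s|=\delta}\frac{g(s)I'(s)}{y-I(s)}\,ds,\qquad
D=g-N\circ I .
\]
Both $N\in\cN$ and $D\in\cW$ depend holomorphically on $(h,\eps,\chi,c)$. For $D$ this follows from the holomorphic functional calculus in $\cW$, because the spectrum of $I$ is the image of the circle $|s|=10\delta$ and so stays well inside the domains of $h$ and $N$.

We first solve the equation $\Pi_+D=0$ for $(\chi,c)$. If $\eps=0$, the integrand defining $N$ is holomorphic on $|s|\le\delta$. Hence $N=0$ and $\Pi_+D=c+s^2-h\circ\chi$. At the base point this vanishes, and its derivative in $(\chi,c)$ is
\[
(\dot\chi,\dot c)\longmapsto\dot c-\frac{2s}{\chi_0'(s)}\,\dot\chi .
\]
This is an isomorphism from $\cW_+\times\C$ to $\cW_+$. The implicit function theorem gives a holomorphic solution, which by uniqueness is real for real data.

It remains to show that $\Pi_+D=0$ implies $D=0$. Let $m(t)$ be the maximum of $|D|$ on $|s|=t\delta$. Since $D$ has only negative Laurent coefficients, it extends holomorphically to $|s|\ge3\delta$ and vanishes at infinity. The Schwarz lemma gives $m(8)\le m(4)/2$.

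On the other hand, apply Cauchy's formula to $g\circ I^{-1}$ between the images of the circles $|s|=\delta$ and $|s|=9\delta$. It gives $g\circ I^{-1}=g_++N$, where $g_+$ is holomorphic on the whole Jordan domain bounded by the outer curve. Thus $D=g_+\circ I$, and the maximum principle gives $m(4)\le m(8)$. It follows that $D=0$.
\end{proof}

\begin{lemma}\label{nonzero}
If $\cU$ is small enough, $(h,\eps)\in\cU$ is real and $\eps>0$, then $N(h,\eps)\ne0$.
\end{lemma}

\begin{proof}
For real $s\in(\sqrt\eps,10\delta)$ the function $I$ is analytic and close to $\chi_0$, since $|A_\eps(s)-s|\le\sqrt\eps$. If $N=0$ then by analytic continuation $h(I)=c+e$ on this interval, where $e=s^2$. As $e\downarrow\eps$,
\[
\frac{dA_\eps}{de}=\frac12\int_0^1(e-\eps\cos2\pi q\theta)^{-1/2}d\theta\asymp|\log(e-\eps)| .
\]
Since $b(\eps)$ is close to $\chi_0'(0)\ne0$, the same estimate holds for $dI/de$. Therefore $|h'(I)|\asymp1/|\log(e-\eps)|$. In particular $I$ tends to a critical point of $h$ near $y_0$. This critical point is non-degenerate, so $|h'(I)|\asymp\sqrt{e-\eps}$. The two estimates are incompatible.
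\end{proof}

We now carry out the surgery. Suppose that $(h,\eps)\in\cU$ is real, and put
\[
K(y)=\frac pq\,y+h(y)+N(y)\qquad\text{on }\Delta(12)\setminus\overline{\Delta(2)} .
\]
Let $X$ be the set of $(\theta,w)\in\C/\Z\times\C$ with $|w|<9\delta$ and $|\im\theta|<M$. The constant $M$ is chosen much larger than both $\sup_{\Delta(12)}|h_0'|$ and the values of $|\im\theta|$ on the part of $\overline Q_L$ over $\Delta(12)$. Having fixed $M$, we shrink $\cU$ as needed below. On $X$ define
\[
P=w^2+\eps\cos2\pi q\theta,\qquad Y=a(P)+w\,b(P),\qquad\Omega_X=d\theta\wedge dY .
\]
The form $\Omega_X$ is close to $\chi_0'(w)\,d\theta\wedge dw$, so it is symplectic. Let $G$ be the time one map of the Hamiltonian flow of $P$ with respect to $\Omega_X$, composed with $\theta\mapsto\theta+p/q$. These two maps commute, and $G$ preserves $P$ and $\Omega_X$. The flow changes $w$ by $O(\eps)$ and $\theta$ by a bounded amount, so $G$ is defined at all the points where we use it.

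\begin{lemma}\label{surgery}
There is a smooth embedding $\hat S:X\to Q$, commuting with conjugation and depending continuously in $C^\infty$ on real $(h,\eps)\in\cU$, with the following properties.
\begin{enumerate}
\item In the coordinates $(\theta,y)$, $\hat S$ is close to $S_0(\theta,w)=(\theta,\chi(w))$, and it equals $S_0$ for $|w|\le4\delta$.
\item For $|w|>5\delta$, $\hat S$ is holomorphic, takes $\Omega_X$ to $\Omega_0$ and conjugates $G$ to $\Rot_{K'(y)}$. Its second coordinate there is $I(s)$, where $s$ is the square root of $P$ that is close to $w$.
\item If $\eps=0$ then $\hat S=S_0$, and the conclusions of (2) hold on all of $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $|w|>\frac72\delta$ the function $s=w(1+\eps w^{-2}\cos2\pi q\theta)^{1/2}$ is defined, and $(\theta,s)$ are coordinates. In these coordinates
\[
Y=a(s^2)+s\,(1-\eps s^{-2}\cos2\pi q\theta)^{1/2}\,b(s^2).
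\]
This function has period $1/q$ in $\theta$, and by \eqref{I} its mean is $I(s)$. Define
\[
\phi=\frac1{I'(s)}\int_0^\theta\frac{\partial Y}{\partial s}(\theta',s)\,d\theta',\qquad S=(\phi,I(s)).
\]
Then $S$ commutes with translation by $1/q$ in the first coordinate, and $d\phi\wedge dI=d\theta\wedge dY$. By \eqref{energy}, $P=(h+N)(I)-c$. Hence $S$ takes the Hamiltonian flow of $P$ to that of $(h+N)(y)$, and so conjugates $G$ to $\Rot_{K'(y)}$.

For $\eps=0$ we have $S=S_0$. In general $S-S_0$ is a well defined $\C^2$-valued function that tends to zero with $\eps$. Choose a smooth real function $\kappa$ that is $0$ on $[0,4\delta]$ and $1$ on $[5\delta,\infty)$, and put $\hat S=S_0+\kappa(|w|)(S-S_0)$. This is an embedding for small $\eps$, and (1) and (2) hold. If $\eps=0$ then $Y=\chi(w)$ and $P=h(\chi(w))-c$ on all of $X$, which gives (3).
\end{proof}

We refer to the images under $\hat S$ of the complex structure of $X$, of $\Omega_X$ and of $G$ as the {\em pendulum structures}. They are defined over $\Delta(8)$. Over the complement of $\Delta(6)$ they agree, where defined, with $J_0$, $\Omega_0$ and $\Rot_{K'(y)}$.

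\begin{remark}\label{real picture}
Suppose $\eps>0$. The real annulus $\{P\le(7\delta)^2\}$ is $G$-invariant, and $\hat S$ maps it onto the band $I(-7\delta)\le y\le I(7\delta)$ in $S^2$. We call this the {\em resonance band}. Its $\Omega_X$-area is $I(7\delta)-I(-7\delta)$ by Stokes' theorem, and this is also its $\Omega_0$-area.

The points $(k/q,0)$ are non-degenerate saddles of $P$, and they form one hyperbolic periodic orbit of $G$. The level set $\{P=\eps\}$ consists of this orbit and its separatrices. Following \cite{fh}, we call its image a {\em necklace}. Every other level set in the band is finite or is a union of circles on which $G^q$ is conjugate to a rotation.
\end{remark}

\section{Opening infinitely many resonances}\label{many}

Suppose that we are given $n$ sets of data as in Notation~\ref{tube}, indexed by $j$, and that the closed disks $\overline{\Delta_j(12)}$ are disjoint from each other and from $\Lambda$. Write $\nu_j:\cU_j\to\cN_j$ for the map $(h,\eps)\mapsto N$ of Lemma~\ref{match}. For $N\in\cN_j$ let $N^\flat=N-\alpha y-\beta y^2$, where the constants are chosen so that $(N^\flat)'(\pm1)=0$. Given real $N_j\in\cN_j$, define
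\[
K=K_0+\sum_{j=1}^nN_j^\flat,\qquad h_j=K-\frac{p_j}{q_j}\,y-N_j .
\]
The function $h_j$ extends to an element of $\cH_j$, which depends continuously and affinely on $(N_1,\dots,N_n)$.

\begin{defn}
A {\em configuration with $n$ resonances} consists of such data, together with numbers $\eps_j>0$, for which $(h_j,\eps_j)\in\cU_j$ and
\begin{equation}\label{system}
N_j-\nu_j(h_j,\eps_j)=0,\qquad j=1,\dots,n .
\end{equation}
We also require that the derivative of the left hand side with respect to $(N_1,\dots,N_n)$ be invertible.
\end{defn}

A configuration determines a triple $(J,\Omega,F)$. We use the pendulum structures over each $\Delta_j(8)$, and $J_0$, $\Omega_0$, $\Rot_{K'(y)}$ over the complement of $\bigcup\Delta_j(6)$. By Lemma~\ref{surgery} and Remark~\ref{real picture} this is a model, provided that the image of $F$ lies in $Q_L$. That will always be the case, because $F$ will be close to $T$. The empty configuration has the model $(J_0,\Omega_0,T)$.

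\begin{lemma}\label{add}
Suppose that a configuration with $n$ resonances is given. Suppose that $y_{n+1}\in(-1,1)$ lies outside $\Lambda\cup\bigcup_{j\le n}\overline{\Delta_j(12)}$, that $K'(y_{n+1})=p/q$ and that $K''(y_{n+1})>0$. Choose data as in Notation~\ref{tube} for $h_0=K-py/q$ at $y_{n+1}$, with $\overline{\Delta_{n+1}(12)}$ disjoint from that set.

Then for all small $\eps_{n+1}>0$ there is a configuration with these $n+1$ resonances and the same $\eps_1,\dots,\eps_n$. As $\eps_{n+1}\to0$, its functions $N_j$ converge to $N_1,\dots,N_n,0$, and its model converges to the given model.
\end{lemma}

\begin{proof}
For $\eps_{n+1}=0$ the last equation of the enlarged system \eqref{system} is just $N_{n+1}=0$. So $(N_1,\dots,N_n,0)$ is a solution, and the derivative there is block triangular with invertible diagonal blocks. The implicit function theorem gives a continuous family of solutions with invertible derivative. The models depend continuously on $\eps_{n+1}\ge0$. By Lemma~\ref{surgery}(3), the new surgery changes nothing when $\eps_{n+1}=0$.
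\end{proof}

The next lemma is used only to prove that the normal forms diverge. It is a form of the classical quasi-analyticity argument for rapidly convergent Borel series.

\begin{lemma}\label{separate}
For each configuration with $n\ge1$ resonances there are an integer $d$ and a number $\gamma>0$ with the following property. Suppose that $y\in\Lambda$, that $1\le m\le n$ is an integer, and that some $\Delta_j(12)$ lies in the closed disk of radius $1/(2m)$ about $y$. If $\Phi$ is holomorphic and bounded by $n$ on the open disk of radius $1/m$ about $y$, then
\[
\max_{0\le k\le d}|K^{(k)}(y)-\Phi^{(k)}(y)|>\gamma .
\]
\end{lemma}

\begin{proof}
By Montel's theorem the triples $(y,m,\Phi)$ in question form a compact set. It therefore suffices to show that $K$ and $\Phi$ never have the same Taylor series at $y$.

The function $K$ is holomorphic outside the disjoint closed round disks $B_1,\dots,B_n$, and removing these from the domain of $\Phi$ leaves a connected set. Equality of the Taylor series would thus give $K=\Phi$ on $\Delta_j(12)\setminus B_j$. Since $K-N_j$ is holomorphic on $\Delta_j(12)$, the function $N_j$ would then be entire. It vanishes at infinity, so $N_j=0$. This contradicts Lemma~\ref{nonzero}.
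\end{proof}

\begin{prop}\label{limit}
Every neighborhood of $(J_0,\Omega_0,T)$ contains a model $(J,\Omega,F)$ for which there is an infinite sequence of data as in Notation~\ref{tube} with the following properties.
\begin{enumerate}
\item The disks $\overline{\Delta_j(12)}$ are disjoint from each other and from $\Lambda$. Their diameters tend to zero, they accumulate exactly on $\Lambda$, and $q_j\to\infty$.
\item Over $\Delta_j(8)$ the model is given by pendulum structures with $\eps_j>0$. Over the complement of $\bigcup\Delta_j(6)$ we have $J=J_0$, $\Omega=\Omega_0$ and $F=\Rot_{\omega_\infty(y)}$ for a function $\omega_\infty$ with $\omega_\infty(\pm1)=\omega(\pm1)$.
\item The function $\omega_\infty$ is strictly increasing on $\Lambda$. For each $\lambda\in\Lambda$ there is a divergent power series $\hat\omega_\lambda$ in $y-\lambda$, with positive linear coefficient, such that $\Omega=\Omega_0$ and $F=\Rot_{\hat\omega_\lambda}$ to infinite order at height $\lambda$.
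\end{enumerate}
\end{prop}

\begin{proof}
Choose a sequence $\lambda_n\in\Lambda$ in which each point of a countable dense subset of $\Lambda$ occurs infinitely often. Fix $\tau$ with $0<\tau<\min_{[-1,1]}\omega'$. We construct inductively configurations with $n$ resonances, whose functions $K$ we call $K_n$, such that
\begin{itemize}
\item[$(*)$] on the set $[-1,1]\setminus\bigcup_{j\le n}\Delta_j(3)$, the derivative and all difference quotients of $K_n'$ are greater than $\tau$.
\end{itemize}
This holds for $n=0$.

Suppose that $K_{n-1}$ has been constructed. Since $\Lambda$ is nowhere dense, there is an open interval in $(-1,1)$, within $1/n$ of $\lambda_n$, that misses $\Lambda$ and the disks chosen so far. By $(*)$ it contains a point $y_n$ at which $K_{n-1}'$ is rational with denominator $q_n>n$. Choose $\Delta_n(12)$ about $y_n$ with diameter less than $1/n$, and apply Lemma~\ref{add}.

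As $\eps_n\to0$, the difference $K_n-K_{n-1}$ tends to zero locally uniformly outside $\bigcup_{j\le n}\overline{\Delta_j(2)}$, and so do all its derivatives. Thus $(*)$ holds for small $\eps_n$. Let $d_i$ and $\gamma_i$, for $1\le i<n$, be the constants of Lemma~\ref{separate} for the earlier configurations. We take $\eps_n$ so small that the following also hold.
\begin{enumerate}
\item[(a)] The model moves by less than $2^{-n}\eta_0$ in a fixed complete metric for the $C^\infty$ topology. Here $\eta_0>0$ is as small as we please.
\item[(b)] For each $j<n$, $h_j$ moves by less than $2^{-n}r_j$. Here $r_j>0$ is chosen at stage $j$ so that the closed ball of radius $r_j$ about $(h_j,\eps_j)$ lies in $\cU_j$.
\item[(c)] On $\Lambda$, the derivatives of $K_n-K_{n-1}$ of orders $0,\dots,\max(n,d_1,\dots,d_{n-1})$ are smaller than $2^{-n}\min(1,\gamma_1,\dots,\gamma_{n-1})$ in absolute value.
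\end{enumerate}

By (a) the models converge to a triple close to $(J_0,\Omega_0,T)$. The identities that define a model, including the vanishing of the Nijenhuis tensor, pass to $C^\infty$ limits. So the limit is a model. Item (1) holds by construction. By (b), each $h_j$ converges with $(h_j,\eps_j)$ staying in $\cU_j$. Together with $K_n'(\pm1)=\omega(\pm1)$, this gives (2).

By (c), for $\lambda\in\Lambda$ the Taylor series of $K_n$ at $\lambda$ converge coefficientwise to a formal series $\hat K_\lambda$. Put $\hat\omega_\lambda=\hat K_\lambda'$. Near height $\lambda$ the $n$th model is $(J_0,\Omega_0,\Rot_{K_n'})$, so the statement about jets in (3) follows from $C^\infty$ convergence. Monotonicity, and positivity of the linear coefficient, follow from $(*)$.

Finally, suppose that $\hat K_\lambda$ converges. Its sum $\Phi$ is bounded on the disk of radius $1/m$ about $\lambda$ for some integer $m$. By (1), some $\Delta_j(12)$ lies within $1/(2m)$ of $\lambda$. Choose $n$ greater than $j$, $m$ and the bound for $|\Phi|$. By (c), the derivatives of $K_n$ and $\Phi$ at $\lambda$ of order at most $d_n$ differ by less than $\gamma_n$. This contradicts Lemma~\ref{separate}. Hence $\hat K_\lambda$ diverges, and so does $\hat\omega_\lambda$.
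\end{proof}

\section{Proof of Theorem~\ref{main}}

Let $(J,\Omega,F)$ be given by Proposition~\ref{limit} and let $\Psi$ be given by Lemma~\ref{straighten}. If the model is close enough to $(J_0,\Omega_0,T)$, then
\[
f=\Psi F\Psi^{-1}
\]
is defined and holomorphic on $Q_r$ and is within $\eta$ of $T$ there. It preserves $\Omega_0$ and commutes with $\sigma$. On $S^2$ the maps $\Psi$ and $f$ are $C^1$-close to the identity and to $T$ respectively, so both are diffeomorphisms. Thus $f|_{S^2}$ is analytic and area preserving, and (1) holds.

\medskip
\noindent{\em Proof of (2).} The sphere is the union of the countably many resonance bands and of parallels on which $F$ is a rotation. Each ergodic $F$-invariant measure is therefore carried by one of these parallels or by a level set of $P$ in one of the bands. By Remark~\ref{real picture} it has entropy zero; on a necklace, only the periodic orbit is recurrent. The variational principle now shows that $F|_{S^2}$, and hence $f|_{S^2}$, has zero topological entropy.

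\medskip
\noindent{\em Proof of (3).} We have $\Psi^*\Omega_0=\Omega$, and $\Omega=\Omega_0$ over $\Lambda$. This gives the value of $\mu(Z)$. For $y\in\Lambda\cap(-1,1)$ we have $J=J_0$ along the complex curve at height $y$. So $\theta\mapsto\Psi(\theta,y)$ is holomorphic near $\R/\Z$, and it conjugates rotation by $\omega_\infty(y)$ to $f|_{C_y}$. Monotonicity is part of Proposition~\ref{limit}(3). Each approximating model has the same $1$-jet as $T$ at the poles, so $F$ does too.

\medskip
\noindent{\em Proof of (4).} By Lemma~\ref{surgery}(1), the hyperbolic orbit of $F$ in the $j$th resonance band consists of $q_j$ equally spaced points on one parallel. Since $q_j\to\infty$ and the bands accumulate at every height in $\Lambda$, these orbits accumulate at every point of $\Psi^{-1}(Z)$. At a hyperbolic point of period $q$, the differential of a first integral is a covector fixed by $Df^q$, and so it is zero. By continuity it is zero on $Z$.

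\medskip
\noindent{\em Proof of (5).} Let $y\in\Lambda$, and let $\Phi$ be an analytic first integral on a connected invariant open neighborhood of $C_y$. There is a sequence of distinct necklaces of $f$ that converges to $C_y$ and is disjoint from it. All points of a necklace are asymptotic to its hyperbolic orbit. So $\Phi$ is constant on each necklace in its domain, and the constant is a critical value. An analytic function has only finitely many critical values on a compact set. After passing to a subsequence, $\Phi$ therefore takes the same value $c$ on all of these necklaces.

Let $\ell$ be a short analytic arc that crosses $C_y$ transversely or, if $C_y$ is a point, passes through it. Each necklace separates $C_{-1}$ from $C_1$, so all but finitely many of the chosen necklaces meet $\ell$, at points converging to $\ell\cap C_y$. Hence $\Phi=c$ on $\ell$. Such arcs sweep out a set with non-empty interior, so $\Phi$ is constant.

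Now consider a point of $S^2$ whose height is not in $\Lambda$. If it lies in a resonance band, then $P\circ\hat S^{-1}$ is a first integral of $F$ on the invariant annulus $\hat S(\{P<(\frac{15}2\delta)^2\})$. If not, then the point lies in an open band or cap that misses all the resonance bands, because these accumulate only over $\Lambda$. There $y$ is a first integral. In both cases the integral extends $J$-holomorphically to a neighborhood in $Q$, so its composition with $\Psi^{-1}$ is real analytic.

\medskip
\noindent{\em Proof of (6).} By Proposition~\ref{limit}(3), the coordinates $(\theta,y-\lambda)$, transported by $\Psi$, exhibit $\hat\omega_\lambda$ as a normal form of $f$ along $C_\lambda$. When $\lambda=\pm1$ they are symplectic polar coordinates, up to orientation. The series $\hat\omega_\lambda$ diverges, and this completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{ak}
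D.~V. Anosov and A.~B. Katok.
\newblock New examples in smooth ergodic theory. Ergodic diffeomorphisms.
\newblock {\em Trans. Moscow Math. Soc.}, 23:1--35, 1970.

\bibitem{berger1}
P.~Berger.
\newblock Analytic pseudo-rotations.
\newblock {\em Ann. of Math. (2)}, 199, 2024.

\bibitem{berger2}
P.~Berger.
\newblock Analytic pseudo-rotations II: a principle for spheres, disks and annuli.
\newblock Preprint, 2024.

\bibitem{cj}
X.~Chen and X.~Jiang.
\newblock A proof of the analytic entropy conjecture.
\newblock arXiv:2610.14065, 2026.

\bibitem{demailly}
J.-P. Demailly.
\newblock Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete.
\newblock {\em Ann. Sci. \'Ecole Norm. Sup. (4)}, 15:457--511, 1982.

\bibitem{fh}
J.~Franks and M.~Handel.
\newblock Entropy zero area preserving diffeomorphisms of $S^2$.
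\newblock {\em Geom. Topol.}, 16:2187--2284, 2012.

\bibitem{gz}
G.~Gorni and G.~Zampieri.
\newblock Analytic-non-integrability of an integrable analytic Hamiltonian system.
\newblock {\em Differential Geom. Appl.}, 22:287--296, 2005.

\bibitem{katok}
A.~Katok.
\newblock Lyapunov exponents, entropy and periodic orbits for diffeomorphisms.
\newblock {\em Inst. Hautes \'Etudes Sci. Publ. Math.}, 51:137--173, 1980.

\bibitem{krikorian}
R.~Krikorian.
\newblock On the divergence of Birkhoff normal forms.
\newblock {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 135:1--181, 2022.

\bibitem{lct}
P.~Le~Calvez and F.~A. Tal.
\newblock Forcing theory for transverse trajectories of surface homeomorphisms.
\newblock {\em Invent. Math.}, 212:619--729, 2018.

\bibitem{llz}
F.~Liu, X.~Liu and X.~Zhang.
\newblock Analytic Liouville integrable geodesic flow has zero entropy.
\newblock arXiv:2610.16640, 2026.

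\bibitem{moser}
J.~Moser.
\newblock {\em Stable and random motions in dynamical systems}.
\newblock Annals of Mathematics Studies 77, Princeton University Press, 1973.

\bibitem{siegel}
C.~L. Siegel.
\newblock \"Uber die Existenz einer Normalform analytischer Hamiltonscher Differentialgleichungen in der N\"ahe einer Gleichgewichtsl\"osung.
\newblock {\em Math. Ann.}, 128:144--170, 1954.

\bibitem{ushiki}
S.~Ushiki.
\newblock Sur les liaisons-cols des syst\`emes dynamiques analytiques.
\newblock {\em C. R. Acad. Sci. Paris S\'er. A}, 291:447--449, 1980.

\bibitem{zehnder}
E.~Zehnder.
\newblock Homoclinic points near elliptic fixed points.
\newblock {\em Comm. Pure Appl. Math.}, 26:131--182, 1973.

\end{thebibliography}

\end{document}
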